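\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\REu}{\mathsf{REu}}
\newcommand{\Bro}{\mathsf{Br\ddot{o}}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\D}{\,\mathrm{d}}
\newcommand{\bphi}{\bar\varphi}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Div}{div}

\title{Generalized incompressible flows and the Br\"odinger problem as large deviations of the Coulomb gas}
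\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive Brenier's least action principle for incompressible fluids, and its entropic version known as the Br\"odinger problem, from an interacting particle system in every dimension $d\geq2$.
The system is the Coulomb gas on the torus with Langevin dynamics, in the quasi-neutral regime where the intensity $\kappa$ of the repulsion diverges with the number $N$ of particles.
We prove a full large deviation principle for the empirical measure of the trajectories.
The rate function is the Br\"odinger functional when the noise is fixed, and Brenier's action when it vanishes.
At fixed noise the result holds for point charges and $1\ll\kappa\ll N/\log^2N$ if $d=2$, and for charges smeared at the interparticle distance and $1\ll\kappa\ll N^{2/d}/\log N$ if $d\geq3$.
In particular, a cold gas conditioned on realizing the short-time flow map of a smooth Euler solution follows that solution.
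The main tool is a deterministic screening inequality obtained from a Poisson--Boltzmann equation.
\end{abstract}

\tableofcontents

\section{Introduction}

According to V.~Arnold \cite{Arn}, an ideal incompressible fluid follows geodesics of the group of volume preserving diffeomorphisms.
Shortest paths need not exist \cite{Shn}, and Y.~Brenier \cite{Bre89} recovered existence by minimizing the kinetic action over \emph{generalized incompressible flows}, that is, laws of random paths which are uniformly distributed at each time.
M.~Arnaudon, A.B.~Cruzeiro, C.~L\'eonard and J.-C.~Zambrini \cite{ACLZ} then replaced the action by the entropy relative to the Brownian motion.
This is the \emph{Br\"odinger problem}.
A.~Baradat and L.~Monsaingeon \cite{BM} proved that it $\Gamma$-converges to Brenier's problem when the diffusivity vanishes, in the same way as the Schr\"odinger problem converges to optimal transport.

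One piece of this analogy is missing.
Schr\"odinger's problem is a question about a gas: it describes the most likely evolution of many independent particles given an unlikely observation \cite{Foe,Leo14}.
In the Br\"odinger problem the particles are still independent, and incompressibility is imposed on them by hand.
One would like a system which is incompressible \emph{by itself} and whose fluctuations are governed by the Br\"odinger functional or, at low noise, by the action of Euler's equations.
The closest result in this direction is due to M.~Kotowski and B.~Vir\'ag \cite{KV}.
For the interchange process on an interval they obtained Brenier's action as a large deviation upper bound, with a matching lower bound at sufficiently regular minimizers.
See also \cite{QRV,CRW,BCGJ} for related results on lattice gases.
However, exchanges of particles carry no net current, so they cannot produce a classical incompressible flow.
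We know of no earlier derivation of the two functionals from interacting particles in dimension $d\geq2$.

In this paper we give such a derivation for the Coulomb gas,
\[
\mathrm dX^i_t=-\frac\kappa N\sum_{j\neq i}\nabla W(X^i_t-X^j_t)\D t+\sqrt\nu\D B^i_t,\qquad i=1,\dots,N,
\]
where $W$ is the Coulomb kernel of the torus, regularized at a small scale when $d\geq 3$.
For fixed $\kappa$ this is a mean-field system.
Its large deviations go back to \cite{DG} for regular kernels, lead to the mean-field Schr\"odinger problem \cite{BCGL}, and were studied for some singular kernels in \cite{Fon,HC}.
We are interested in the \emph{quasi-neutral} regime $\kappa\to\infty$, where the repulsion forbids any macroscopic compression.
For Newtonian dynamics and well-prepared data, this regime leads to Euler's equations as a law of large numbers \cite{Bre00,HKI,RS}, up to the scale $\kappa\sim N^{2/d}$ \cite{RS}.
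Here the particles have no inertia, and Euler's equations appear as the most likely way to realize a rare event.

\paragraph{Informal presentation of the contents.}
Our main result (Theorem~\ref{thm:main}) is a large deviation principle for the empirical measure of the $N$ trajectories.
It states that, at this level of description, the only effect of the interaction is to make the flow incompressible.
This is not a perturbative statement.
For point charges in the plane, for instance, an integration by parts shows that the mean square force on a particle is asymptotic to $\nu\kappa/2$.
The entropy per particle relative to independent Brownian motions therefore diverges.
These large forces must be shown to average out, not only typically but under every deviation of finite cost.
In particular they must not form thin barriers which would hinder diffusion.

Our second result (Theorem~\ref{thm:screen}) provides this control.
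In \emph{every} configuration, we split the potential felt by a particle into two parts.
The first is rough but uniformly small, and can be removed by a corrector, as in homogenization theory \cite{KiVa}.
The second may be large, but its Laplacian has a favorable sign when summed over the particles.
The splitting is defined by a Poisson--Boltzmann equation with a very steep nonlinearity.

The upper bound follows from this estimate and from the weighted $L^2$ method of E.B.~Davies \cite{Dav}.
For the lower bound we color the particles, an idea used in \cite{QRV}, and construct a tilted dynamics whose law at each time is explicit.
Finally we answer Schr\"odinger's question for the gas (Corollary~\ref{cor:cond}).

\paragraph{Outline.}
Section~\ref{sec:setting} describes the model, states the results and collects some preliminaries.
The screening estimates are proved in Section~\ref{sec:screen}.
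Sections~\ref{sec:upper} and~\ref{sec:lower} contain the upper and lower bounds, and Section~\ref{sec:cond} deals with the conditioned gas.
The additional arguments needed for point charges in dimension two are deferred to Appendix~\ref{app:point}.

\section{Setting and main statements}\label{sec:setting}

We work on the torus $\T^d=\R^d/\Z^d$, $d\geq2$, with distance $\dist$ and Lebesgue measure $\Leb$.
We write $\Omega=C([0,1];\T^d)$ and endow the set $\mathcal P(\Omega)$ of probability measures on $\Omega$ with the narrow topology.
For $P\in\mathcal P(\Omega)$, $P_t$ is the law of $\omega_t$ and $P_{0,1}$ is the law of $(\omega_0,\omega_1)$.
The relative entropy is denoted by $H(\cdot\,|\,\cdot)$.

\subsection{The particle system}

Let $g$ be the Coulomb kernel, defined by $-\Delta g=\delta_0-1$ and $\int g=0$.
Fix a smooth radial probability density $\chi_1$ supported in the unit ball.
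For $0<\eta<1/4$ we set
\[
\chi=\eta^{-d}\chi_1(\cdot/\eta),\qquad W=g*\chi*\chi .
\]
This is the interaction of two charges of radius $\eta$.
When $d=2$ we also allow point charges, $\eta=0$ and $W=g$.
The energy and the Gibbs measures on $(\T^d)^N$ are
\[
V(x)=\frac1N\sum_{i<j}W(x_i-x_j),\qquad \mu_\theta=Z_\theta^{-1}e^{-\theta V}.
\]
Given parameters $\kappa_N,\nu_N>0$ and $\eta_N$, we consider
\begin{equation}\label{eq:sde}
\mathrm dX_t=-\kappa_N\nabla V(X_t)\D t+\sqrt{\nu_N}\D B_t,\qquad X_0\sim\mu_{\theta_N},\qquad\theta_N=\frac{2\kappa_N}{\nu_N}.
\end{equation}
The process $X=(X^1,\dots,X^N)$ is stationary and reversible.
We call $\PP$ its law, and we study the empirical measure
\[
L_N=\frac1N\sum_{i=1}^N\delta_{X^i}\in\mathcal P(\Omega).
\]
The size of the microscopic effects is measured by
\[
\ell_N=\eta_N^2+\frac{G_N}N,\qquad G_N=\begin{cases}\log N&\text{if }d=2,\\ \eta_N^{2-d}&\text{if }d\geq3.\end{cases}
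\]

\subsection{The variational problems}

A measure $P\in\mathcal P(\Omega)$ is \emph{incompressible} if $P_t=\Leb$ for all $t$.
Let $R^\nu$ be the Brownian motion on $\T^d$ with diffusivity $\nu$ and uniform initial law.
Let $A(\omega)=\frac12\int_0^1|\dot\omega_t|^2\D t$ be the kinetic action, equal to $+\infty$ outside $H^1$.
For incompressible $P$ we set
\[
I_\nu(P)=\nu H(P\,|\,R^\nu)\quad\text{if }\nu>0,\qquad I_0(P)=\int A(\omega)\D P(\omega),
\]
and $I_\nu(P)=+\infty$ if $P$ is not incompressible.
These functionals have compact sublevel sets.
Let $\gamma$ be a probability measure on $\T^d\times\T^d$ whose two marginals are $\Leb$.

\paragraph{Brenier's problem.}
The problem $\REu(\gamma)$ consists in minimizing $I_0(P)$ under the constraint $P_{0,1}=\gamma$.
Its value is finite and attained \cite{Bre89}.

\paragraph{The Br\"odinger problem.}
For $\nu>0$, the problem $\Bro_\nu(\gamma)$ consists in minimizing $I_\nu(P)$ under the same constraint.
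If $H(\gamma\,|\,\Leb\otimes\Leb)<\infty$, its value is finite and it has a unique solution \cite{ACLZ}.

\subsection{Contributions}

Our main result identifies $I_\nu$ as the rate function of the gas.

\begin{Thm}\label{thm:main}
Assume that $\kappa_N\to\infty$, that $\nu_N\to\nu\in[0,\infty)$, and that one of the following conditions holds:
\begin{enumerate}[label=(\alph*)]
\item $\theta_N\,\ell_N\log N\to0$;
\item $\nu=0$ and $\kappa_N^2\,\ell_N\log N\to0$.
\end{enumerate}
Then $L_N$ satisfies the large deviation principle with speed $N/\nu_N$ and rate function $I_\nu$.
That is, for all open $O$ and closed $F$ in $\mathcal P(\Omega)$,
\[
\liminf_{N\to\infty}\frac{\nu_N}N\log\PP(L_N\in O)\geq-\inf_OI_\nu,\qquad
\limsup_{N\to\infty}\frac{\nu_N}N\log\PP(L_N\in F)\leq-\inf_FI_\nu.
\]
\end{Thm}

For point charges in dimension two, condition (a) reads $\theta_N\ll N/\log^2N$.
For $d\geq3$ and $\eta_N=N^{-1/d}$ it reads $\theta_N\ll N^{2/d}/\log N$.
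Smaller charges are allowed as well, as long as $\theta_N\eta_N^{2-d}\ll N/\log N$.
Condition (b) lets the noise vanish arbitrarily fast.
The case $\nu=0$ performs the limit of many particles simultaneously with the small noise limit of \cite{BM}.

\begin{Rem}
At $\theta_N\sim N^{2/d}$ the interaction of two neighbors becomes comparable to the temperature \cite{Ser}, and one expects the diffusivity to be renormalized.
Condition (a) should thus be optimal up to logarithms, but we do not prove this.
We do not treat point charges in dimension $d\geq3$.
\end{Rem}

The answer to Schr\"odinger's question follows.
Fix a distance metrizing narrow convergence on $\mathcal P(\T^d\times\T^d)$.
Let $E_{N,r}$ be the event that $(L_N)_{0,1}$ is at distance less than $r$ from $\gamma$.

\begin{Cor}\label{cor:cond}
Make the assumptions of Theorem~\ref{thm:main}, and if $\nu>0$ assume that $H(\gamma\,|\,\Leb\otimes\Leb)<\infty$.
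Let $c$ be the value and $\mathcal S$ the set of solutions of $\Bro_\nu(\gamma)$ if $\nu>0$, and of $\REu(\gamma)$ if $\nu=0$.
Then
\[
\lim_{r\to0}\liminf_{N\to\infty}\frac{\nu_N}N\log\PP(E_{N,r})=\lim_{r\to0}\limsup_{N\to\infty}\frac{\nu_N}N\log\PP(E_{N,r})=-c .
\]
Moreover, for every open set $O\supset\mathcal S$ and all small enough $r$,
\[
\PP(L_N\in O\,|\,E_{N,r})\to1\qquad\text{as }N\to\infty.
\]
\end{Cor}

Both bounds in Theorem~\ref{thm:main} rest on the following static result.

\begin{Thm}\label{thm:screen}
Let $\eta_N>0$, and let $\theta=\theta_N\to\infty$ be any sequence such that
\[
\delta:=(\theta\,\ell_N\log N)^{1/4}\to0 .
\]
Write $\mu=\mu_\theta$.
\begin{enumerate}[label=(\roman*)]
\item For each $K$ there is $C_K$ such that, for large $N$, all positive functions $u_1,\dots,u_N$ on $\T^d$ with $\|\log u_i\|_{C^2}\leq K$, and all smooth $\Phi$ on $(\T^d)^N$,
\[
\int\Big(|\nabla\Phi|^2+\Phi^2\sum_{i=1}^N\frac{\Delta u_i}{u_i}(x_i)\Big)\D\mu\geq-C_K\,\delta N\int\Phi^2\D\mu .
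\]
\item There are smooth functions $q_1,\dots,q_N\geq0$ on $(\T^d)^N$ such that $q_i\mu$ does not depend on $x_i$ and $\max_i\int|q_i-1|^2\D\mu\to0$.
\end{enumerate}
\end{Thm}

For independent uniform particles, (i) holds with zero on the right-hand side.
Point (ii) implies that the law of one particle, given the positions of all the others, is asymptotically uniform.

\subsection{Notations and preliminary results}

We drop the index $N$ from $\kappa,\theta,\eta,\ell,G$, and $N$ is always large.
The constant $C$ depends only on $d$ and $\chi_1$, unless otherwise indicated.
Our assumptions imply $\ell\to0$ and $\kappa\ell\to0$.
If $d\geq3$ they also imply $\eta\geq N^{-20}$.

\emph{Until the appendix we assume $\eta\geq N^{-20}$ in dimension two as well.}
Then $W$ is smooth, and the usual bounds on $g$ give
\begin{equation}\label{eq:kernel}
\big\||g|*\chi\big\|_\infty\leq CG\leq CN\ell,\qquad \eta^{2-d}\leq G,\qquad\Delta W\leq1 .
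\end{equation}

\paragraph{The Gibbs measure.}
For $k\in\Z^d$ we write $\hat x(k)=\frac1N\sum_je^{-2\mathrm i\pi k\cdot x_j}$.

\begin{Lem}\label{lem:static}
For all $\theta>0$ we have $1\leq Z_\theta\leq e^{C\theta N\ell}$ and $\mu_\theta\leq e^{C\theta N\ell}$.
For $k\neq0$ and $s>0$ there is $c>0$ such that $\mu_\theta(|\hat x(k)|\geq s)\leq e^{-c\theta N}$ for large $N$.
\end{Lem}

\begin{proof}
Since $\int V=0$, Jensen's inequality gives $Z_\theta\geq1$.
The other claims follow from
\[
V(x)=\frac N2\sum_{k\neq0}\hat W(k)|\hat x(k)|^2-\frac{W(0)}2,
\]
because $W(0)\leq CN\ell$, $\hat W\geq0$ and $\hat W(k)\to(2\pi|k|)^{-2}$.
\end{proof}

\paragraph{Time reversal.}
The next lemma is a consequence of the forward-backward decomposition of T.~Lyons and W.~Zheng \cite{LZ}.
Increments are computed after lifting the paths to $\R^d$.

\begin{Lem}\label{lem:LZ}
If $\Theta:C([0,1];\R^d)\to[0,\infty]$ is convex and measurable, and $\beta$ is a standard Brownian motion in $\R^d$, then
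\[
\E\exp\sum_i\Theta(X^i-X^i_0)\leq\big(\E\exp\Theta(\sqrt{\nu_N}\beta)\big)^N .
\]
\end{Lem}

\begin{proof}
The reversed process $X_{1-t}$ solves \eqref{eq:sde} with another Brownian motion $\check B$.
Subtracting the two equations removes the drift:
\[
X_t-X_0=\frac{\sqrt{\nu_N}}2\big(B_t+\check B_{1-t}-\check B_1\big).
\]
Both $B_t$ and $\check B_{1-t}-\check B_1$ are standard Brownian motions in $\R^{dN}$, and we conclude by convexity.
\end{proof}

\paragraph{Integration by parts.}
Let $Y=(Y_1,\dots,Y_N)$ be a vector field on $(\T^d)^N$, and set
\[
\mathcal D(Y)=-\frac2\mu\sum_i\Div_{x_i}(\mu Y_i)-|Y|^2 .
\]
Expanding $\int|2\nabla\Phi-\Phi Y|^2\D\mu\geq0$ gives
\begin{equation}\label{eq:ibp}
4\int|\nabla\Phi|^2\D\mu\geq\int\Phi^2\,\mathcal D(Y)\D\mu .
\end{equation}
Note that $Y_i$ needs to be differentiable in the variable $x_i$ only.

\section{Screening of the Coulomb potential}\label{sec:screen}

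In this section we prove Theorem~\ref{thm:screen}.
Its assumptions give $1\leq\theta\leq N$ and $\delta\geq N^{-1/4}$.
As a function of $x_i$, the density $\mu$ is proportional to $e^{-\varphi_i(x_i)}$, where
\[
\varphi_i(y)=\frac\theta N\sum_{j\neq i}W(y-x_j).
\]
For a smooth density $n$ generating the potential $\varphi=\theta g*n$, one has
\[
\int(-\Delta\varphi)\,n=\theta\int(n-1)^2\geq0 .
\]
For particles this sign is destroyed by the absence of self-interaction, and the error can be of order $\theta$.
The following lemma restores it, at the price of a uniformly small modification of the potential.

\begin{Lem}\label{lem:fund}
To each configuration $x$ one can associate a number $\Sigma(x)\geq0$ and smooth functions $r_1,\dots,r_N$ on $\T^d$, all measurable in $x$, with the following properties.
The function $r_i$ does not depend on $x_i$, and $\bphi_i=\varphi_i-r_i$ satisfies
\begin{gather}
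\|r_i\|_\infty+\eta\|\nabla r_i\|_\infty\leq C\delta,\qquad-\Delta\bphi_i\geq-C\theta,\label{eq:fund1}\\
\frac1N\sum_ie^{r_i(x_i)}(-\Delta\bphi_i)(x_i)\geq\theta\Big(\frac\delta4\Sigma(x)-CN^{-5}\Big).\label{eq:fund2}
\end{gather}
Moreover, if $\Sigma(x)\leq1/N$ then $\|\varphi_i\|_\infty\leq C\delta$ for all $i$.
\end{Lem}

Let us first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:screen}]
Let $\xi_i$ be vector fields on $\T^d$ with $\|\xi_i\|_{C^1}\leq K$.
We use \eqref{eq:ibp} with
\begin{equation}\label{eq:Y}
Y_i=\lambda_i\,(\xi_i+\nabla\bphi_i)(x_i),\qquad\lambda_i=e^{r_i(x_i)}.
\end{equation}
As a function of $x_i$, $\lambda_i\mu$ is proportional to $e^{-\bphi_i}$.
Hence $\mathcal D(Y)=\sum_iT_i$, where
\begin{equation}\label{eq:Ti}
T_i=-2\lambda_i\Div\xi_i-2\lambda_i\Delta\bphi_i+|\nabla\bphi_i|^2-\big|\lambda_i\xi_i+(\lambda_i-1)\nabla\bphi_i\big|^2
\end{equation}
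and all functions are evaluated at $x_i$.
Since $|\lambda_i-1|\leq C\delta$, the last square is at most
\[
(1+\delta)\lambda_i^2|\xi_i|^2+(1+\delta^{-1})(\lambda_i-1)^2|\nabla\bphi_i|^2\leq|\xi_i|^2+C\delta K^2+|\nabla\bphi_i|^2 .
\]
Therefore
\begin{equation}\label{eq:Ti2}
T_i\geq-2\Div\xi_i-|\xi_i|^2-C(K+K^2)\delta-2\lambda_i\Delta\bphi_i,
\end{equation}
and \eqref{eq:fund2} yields, for every configuration,
\begin{equation}\label{eq:key}
\mathcal D(Y)\geq\sum_i\big(-2\Div\xi_i-|\xi_i|^2\big)(x_i)-C(K+K^2)\delta N+\frac{\theta\delta N}2\Sigma-C\theta N^{-4}.
\end{equation}
For $\xi_i=2\nabla\log u_i$ we have $-2\Div\xi_i-|\xi_i|^2=-4\Delta u_i/u_i$, and (i) follows.

Now take $\Phi=1$, $\xi_i=0$ and $K=0$.
We get $\int\Sigma\D\mu\leq CN^{-5}/\delta\leq N^{-4}$.
By the last assertion of the lemma, the event $A_i=\{\|\varphi_i\|_\infty\leq C\delta\}$ has probability at least $1-N^{-3}$.
This event does not depend on $x_i$.
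Let $\pi_i=e^{-\varphi_i}/\int e^{-\varphi_i}$ be the conditional density of $x_i$ given the other particles, and put
\begin{equation}\label{eq:q}
q_i=\frac{\mathbf 1_{A_i}}{\pi_i(x_i)} .
\end{equation}
Then $q_i\mu$ does not depend on $x_i$, and $|q_i-1|\leq C\delta$ on $A_i$.
To obtain (ii) it remains to replace $\mathbf 1_{A_i}$, for each fixed $N$, by a smooth nonnegative function of $(x_j)_{j\neq i}$ which is close enough to it in $L^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fund}]
\emph{Step 1: the Poisson--Boltzmann equation.}
Let $m=1+\|\chi\|_\infty/N\leq N^{20d}$ and $b=20d+6$, and define
\[
h(s)=m\log\big(1+N^{-b}e^{s/m}\big),\quad f(s)=s-h(s),\quad\psi(t)=N^{-10}\sinh\Big(\frac{5t\log N}\delta\Big).
\]
The function $f$ is a smooth truncation, and $h$ is the excess that it discards.
For $s\geq0$ we have
\begin{equation}\label{eq:h}
0\leq h'\leq1,\quad h(36)\leq N^{-5},\quad h(s-m)\geq\tfrac13h(s),\quad-1\leq f(s)\leq bm\log N,
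\end{equation}
the third inequality by concavity of $z\mapsto\log(1+z)$.

For a smooth function $n\geq0$ with $\int n\leq1$, let $w[n]$ be the solution of
\begin{equation}\label{eq:PB}
-\theta^{-1}\Delta w+\psi(w)=f(n)-\textstyle\int f(n).
\end{equation}
Since $\psi$ is increasing and onto, there are constant sub- and supersolutions, so that $w[n]$ exists, is unique and is smooth.
It depends continuously on $n$.
Integration and the maximum principle give
\begin{equation}\label{eq:mp}
\textstyle\int\psi(w)=0,\qquad-2\leq\psi(w)\leq bm\log N+1 .
\end{equation}
The upper bound is at most a power of $N$, hence $\|w\|_\infty\leq C\delta$.
By \eqref{eq:kernel} we have $m\eta^2\leq C\ell$, hence $\|\Delta w\|_\infty\leq C\theta m\log N\leq C\delta^4/\eta^2$.
The interior gradient estimate for the Laplacian, on balls of radius $\eta/\delta$ in $\R^d$, then gives
\begin{equation}\label{eq:flat}
\|w\|_\infty\leq C\delta,\qquad\eta\|\nabla w\|_\infty\leq C\delta^2 .
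\end{equation}

Given a configuration, we now set
\[
n=\frac1N\sum_j\chi(\cdot-x_j),\qquad n_i=n-\frac1N\chi(\cdot-x_i),\qquad w=w[n],\qquad w_i=w[n_i],
\]
and we define
\[
r_i=\chi*w_i,\qquad\Sigma=\int\big(|\psi(w)|+h(n)\big).
\]
Since $\varphi_i=\theta\,g*\chi*n_i$, equation \eqref{eq:PB} gives
\begin{equation}\label{eq:lap}
-\Delta\bphi_i=\theta\,\chi*\Big(h(n_i)-\textstyle\int h(n_i)+\psi(w_i)\Big).
\end{equation}
As $\int h(n_i)\leq2$, \eqref{eq:fund1} follows from \eqref{eq:mp} and \eqref{eq:flat}.

\smallskip
\emph{Step 2: removing one particle.}
Let $z=\theta\,g*(f(n)-f(n_i))$.
We have $0\leq f(n)-f(n_i)\leq\chi(\cdot-x_i)/N$, so $\|z\|_\infty\leq C\theta\ell$ by \eqref{eq:kernel}.
Moreover
\[
-\theta^{-1}\Delta(w-w_i-z)+\psi(w)-\psi(w_i)=0 .
\]
At a maximum point of $w-w_i-z$ we thus have $w\leq w_i$, and at a minimum point $w\geq w_i$.
Consequently
\begin{equation}\label{eq:stab}
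\|w-w_i\|_\infty\leq2\|z\|_\infty\leq C\delta^4/\log N .
\end{equation}

\smallskip
\emph{Step 3: the weight has the favorable sign.}
Let $\lambda_i=e^{r_i(x_i)}$ and $\Gamma=\psi+\frac\delta4|\psi|$.
We claim that, whenever $\dist(y,x_i)\leq\eta$,
\begin{equation}\label{eq:weight}
\lambda_i\,\psi(w_i(y))\geq\Gamma(w(y))-CN^{-5}.
\end{equation}
If $|w(y)|\leq\delta$, then by \eqref{eq:stab} both $\psi(w(y))$ and $\psi(w_i(y))$ are $O(N^{-5})$, and the claim is clear.
Suppose that $|w(y)|>\delta$.
The logarithmic derivative of $|\psi|$ is bounded by $10\log N/\delta$ on $\{|t|\geq\delta/2\}$, so \eqref{eq:stab} gives $\psi(w_i(y))=\psi(w(y))e^{O(\delta^3)}$.
By \eqref{eq:flat} and \eqref{eq:stab}, $\log\lambda_i=w(y)+O(\delta^2)$.
Hence
\[
\lambda_i\,\psi(w_i(y))=\psi(w(y))\,e^{w(y)+O(\delta^2)} .
\]
The exponential is at least $1+\delta/4$ if $w(y)>\delta$, and at most $1-\delta/4$ if $w(y)<-\delta$.
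This proves \eqref{eq:weight}.

\smallskip
\emph{Step 4: summation over the particles.}
We multiply \eqref{eq:weight} by $\chi(y-x_i)/N$, integrate and sum:
\begin{equation}\label{eq:sum1}
\frac1N\sum_i\lambda_i\,\chi*\psi(w_i)(x_i)\geq\int\Gamma(w)\,n-CN^{-5}.
\end{equation}
The function $\Gamma$ is increasing and has the sign of $\psi$.
Testing \eqref{eq:PB} against $\Gamma(w)$ therefore gives
\[
\int\Gamma(w)f(n)\geq\int f(n)\int\Gamma(w)=\Big(1-\int h(n)\Big)\frac\delta4\int|\psi(w)| .
\]
By \eqref{eq:mp} we have $\int|\psi(w)|\leq4$ and $\Gamma(w)\geq-2$.
Since $n=f(n)+h(n)$, we obtain
\begin{equation}\label{eq:sum2}
\int\Gamma(w)\,n\geq\frac\delta4\int|\psi(w)|-3\int h(n).
\end{equation}
Next, $\frac12\leq\lambda_i\leq2$, and $\frac13h(n)\leq h(n_i)\leq h(n)$ by \eqref{eq:h}.
Thus
\begin{equation}\label{eq:sum3}
\frac1N\sum_i\lambda_i\Big(\chi*h(n_i)(x_i)-\int h(n_i)\Big)\geq\int\Big(\frac n6-2\Big)h(n).
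\end{equation}
Finally $(\frac s6-5)h(s)\geq h(s)-6h(36)$ for all $s\geq0$.
Inserting \eqref{eq:sum1}--\eqref{eq:sum3} in \eqref{eq:lap} proves \eqref{eq:fund2}.

\smallskip
\emph{Step 5: the potential.}
By \eqref{eq:PB},
\[
\theta\,g*\chi*n=\chi*w-\textstyle\int w+\theta\,g*\chi*\big(\psi(w)+h(n)\big).
\]
The left-hand side differs from $\varphi_i$ by at most $C\theta\ell$.
The right-hand side is bounded by $C\delta+C\theta\ell N\Sigma$, and the last assertion follows since $\theta\ell\leq\delta$.
\end{proof}

\section{The upper bound}\label{sec:upper}

Let $[\omega]$ be the $\frac13$-H\"older seminorm of a path.
We apply Lemma~\ref{lem:LZ} with $\Theta=c[\cdot]^2/\nu_N$, where $c>0$ is small enough for Fernique's theorem to apply.
This gives
\[
\PP\Big(\int[\omega]^2\D L_N>K\Big)\leq C^Ne^{-cKN/\nu_N}.
\]
The sets $\{P:\int[\omega]^2\D P\leq K\}$ are compact, so $L_N$ is exponentially tight.
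It is therefore enough (see \cite[Lemma~1.2.18]{DZ}) to prove that, for every $P\in\mathcal P(\Omega)$,
\begin{equation}\label{eq:local}
\inf_{O\ni P\text{ open}}\ \limsup_{N\to\infty}\frac{\nu_N}N\log\PP(L_N\in O)\leq-I_\nu(P).
\end{equation}
For $\nu>0$ we will compare the gas with independent particles.

\begin{Prop}\label{prop:dom}
Assume that $\nu>0$.
Fix times $0=t_0<\dots<t_k=1$ and a finite family $\mathcal F$ of smooth positive functions on $\T^d$.
Uniformly over the choices of $f_{ij}\in\mathcal F$,
\[
\E\prod_{i=1}^N\prod_{j=0}^kf_{ij}(X^i_{t_j})\leq e^{o(N)}\prod_{i=1}^Nz_i,\qquad z_i=\int\prod_{j=0}^kf_{ij}(\omega_{t_j})\D R^{\nu_N}(\omega).
\]
\end{Prop}

\begin{proof}
For $t\in(0,1)$ different from the $t_j$, define the following conditional expectations under $R^{\nu_N}$:
\[
\alpha_i(t,y)=\E\Big[\prod_{t_j<t}f_{ij}(\omega_{t_j})\,\Big|\,\omega_t=y\Big],\qquad
\beta_i(t,y)=\E\Big[\prod_{t_j>t}f_{ij}(\omega_{t_j})\,\Big|\,\omega_t=y\Big].
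\]
Between the times $t_j$ they solve the forward and the backward heat equation respectively.
Set $u_i=\sqrt{\alpha_i\beta_i}$ and $S_i=\frac12\log(\beta_i/\alpha_i)$.
Then $\int u_i^2=z_i$, the functions $\log u_i$ are bounded in $C^2$ uniformly in $i,t,N$, and a direct computation gives
\begin{equation}\label{eq:HJ}
\partial_tS_i+\frac{\nu_N}2|\nabla S_i|^2=-\frac{\nu_N}2\frac{\Delta u_i}{u_i}.
\end{equation}
Let $S(t,x)=\sum_iS_i(t,x_i)$, $U_t(x)=\prod_iu_i(t,x_i)$, and
\[
\Phi_t(x)=e^{-S(t,x)}\,\E\Big[\prod_i\prod_{t_j>t}f_{ij}(X^i_{t_j})\,\Big|\,X_t=x\Big].
\]
The jumps of the two factors at the times $t_j$ cancel, so $\Phi_t$ is continuous in $t$.
Furthermore $\Phi_{1^-}=U_{1^-}$, and the expectation to be estimated equals $\int U_{0^+}\Phi_{0^+}\D\mu$.

The generator of $X$ is $\frac{\nu_N}2\mu^{-1}\Div(\mu\nabla\cdot)$.
Using the backward equation, an integration by parts and \eqref{eq:HJ}, we find
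\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int\Phi_t^2\D\mu
&=\int\Big(\nu_N|\nabla\Phi_t|^2-\big(2\partial_tS+\nu_N|\nabla S|^2\big)\Phi_t^2\Big)\D\mu\\
&=\nu_N\int\Big(|\nabla\Phi_t|^2+\Phi_t^2\sum_i\frac{\Delta u_i}{u_i}\Big)\D\mu .
\end{align*}
As $\nu>0$, condition (a) holds.
By Theorem~\ref{thm:screen}(i), the last expression is at least $-o(N)\int\Phi_t^2\D\mu$.
Hence the expectation is at most
\[
e^{o(N)}\|U_{0^+}\|_{L^2(\mu)}\|U_{1^-}\|_{L^2(\mu)} .
\]
We conclude with Lemma~\ref{lem:static}, which gives $\|U_t\|_{L^2(\mu)}^2\leq e^{o(N)}\prod_iz_i$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:local}]
Suppose first that $P$ is not incompressible.
Then some $P_t$ has a nonzero Fourier coefficient at a frequency $k\neq0$.
By stationarity and Lemma~\ref{lem:static}, a neighborhood of $P$ has probability at most $e^{-c\theta N}$.
Since $\nu_N\theta=2\kappa\to\infty$, the left-hand side of \eqref{eq:local} is $-\infty$.

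Suppose now that $P$ is incompressible and $\nu=0$.
As in \cite{BM}, we use the discrete action
\[
A_k(\omega)=\frac k2\sum_{j=1}^k\dist^2(\omega_{(j-1)/k},\omega_{j/k}),
\]
which is bounded and continuous.
It is smaller than the same expression for the lifted path, which is convex.
For $0<\alpha<1$, Lemma~\ref{lem:LZ} and a Gaussian integration give
\[
\E\exp\Big(\frac{\alpha N}{\nu_N}\int A_k\D L_N\Big)\leq(1-\alpha)^{-kdN/2}.
\]
By Chebyshev's inequality, the left-hand side of \eqref{eq:local} is at most $-\alpha\int A_k\D P$.
We let $\alpha\to1$, and then $k\to\infty$ along the powers of two, for which $A_k$ increases to $A$.

Suppose finally that $P$ is incompressible and $\nu>0$.
Let $F$ be a continuous function of $(\omega_{t_0},\dots,\omega_{t_k})$ and let $s>0$.
Using partitions of unity, we find a finite sum of products $\prod_jf_j(\omega_{t_j})$, with each $f_j$ smooth and positive, which lies between $e^F$ and $e^{F+s}$.
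We bound each factor of $\prod_ie^{F(X^i)}$ by this sum, expand, and apply Proposition~\ref{prop:dom} to each term.
Letting $s\to0$, we obtain
\[
\limsup_{N\to\infty}\frac1N\log\E\exp\Big(N\int F\D L_N\Big)\leq\log\int e^F\D R^\nu .
\]
The left-hand side of \eqref{eq:local} is thus at most $-\nu\big(\int F\D P-\log\int e^F\D R^\nu\big)$.
The supremum of the bracket over such functions $F$ is $H(P\,|\,R^\nu)$.
\end{proof}

\section{The lower bound}\label{sec:lower}

Fix $P$ with $I_\nu(P)<\infty$ and an open set $O\ni P$.
Given an integer $n$, we call \emph{itinerary} of a path the sequence $a=(a_0,\dots,a_{2^n})$ of half-open dyadic cubes of side $2^{-n}$ which it occupies at the times $t_j=j2^{-n}$.
For $Q\in\mathcal P(\Omega)$, let $Q[a]$ be the probability of the itinerary $a$, and set
\[
D_n(Q)=\sum_a\big|Q[a]-P[a]\big| .
\]

By exponential tightness there is a compact set $\mathcal C$ such that
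\[
\limsup_{N\to\infty}\frac{\nu_N}N\log\PP(L_N\notin\mathcal C)<-I_\nu(P).
\]
For some $n$ we have $\mathcal C\cap\{D_n\leq1/n\}\subset O$.
Otherwise, a sequence in $\mathcal C\setminus O$ would converge to a measure having the same finite-dimensional marginals as $P$ at dyadic times, hence to $P$.
We fix such an $n$.
It is then enough to prove that
\begin{equation}\label{eq:goal}
\liminf_{N\to\infty}\frac{\nu_N}N\log\PP\big(D_n(L_N)\leq1/n\big)\geq-I_\nu(P).
\end{equation}
Let $\mathcal I$ be the finite set of itineraries with $P[a]>0$.
Its elements will serve as colors.

\subsection{Approximation by a smooth multiphase flow}

\begin{Lem}\label{lem:phases}
For every $s>0$ there are smooth functions $\rho_a>0$ and smooth vector fields $v_a$ on $[0,1]\times\T^d$, for $a\in\mathcal I$, such that
\begin{gather}
\sum_a\rho_a=1,\qquad\partial_t\rho_a+\Div(\rho_av_a)=0,\qquad\int\rho_a(t,\cdot)=P[a],\label{eq:ph1}\\
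\sum_{a,j}\int_{\T^d\setminus a_j}\rho_a(t_j,\cdot)\leq s^2,\label{eq:ph2}\\
\mathcal K:=\frac12\sum_a\int_0^1\!\!\int\Big|v_a+\frac\nu2\nabla\log\rho_a\Big|^2\rho_a\leq I_\nu(P)+\nu\mathcal E+s,\label{eq:ph3}
\end{gather}
where $\mathcal E=-\sum_a\int\rho_a(0,\cdot)\log\rho_a(0,\cdot)\in[0,\log|\mathcal I|]$.
\end{Lem}

\begin{proof}
Let $P^a$ be $P$ conditioned on the itinerary $a$, and let $\rho_a^0(t)=P[a]\,P^a_t$.
These are densities with sum one, and $\rho^0_a(t_j)$ vanishes outside $a_j$.
Define $\mathcal E^0$ from $\rho^0$ as $\mathcal E$ is defined from $\rho$.

We claim that there are vector fields $b_a$ such that
\begin{equation}\label{eq:FP}
\partial_t\rho^0_a+\Div(\rho^0_ab_a)=\frac\nu2\Delta\rho^0_a,\qquad\frac12\sum_a\iint|b_a|^2\rho_a^0\leq I_\nu(P)+\nu\mathcal E^0 .
\end{equation}
If $\nu=0$, we take for $b_a(t,y)$ the conditional expectation of $\dot\omega_t$ given $\omega_t=y$ under $P^a$.
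If $\nu>0$, we use Girsanov's theorem under a finite entropy condition \cite{Foe,Leo12}.
It says that under $P^a$ the canonical process is a Brownian motion of diffusivity $\nu$ plus an adapted drift $\beta_t$, with
\[
\frac12\E_{P^a}\int_0^1|\beta_t|^2\D t=\nu\big(H(P^a\,|\,R^\nu)-H(P^a_0\,|\,\Leb)\big).
\]
We take for $b_a(t,y)$ the conditional expectation of $\beta_t$ given $\omega_t=y$.
The measures $P^a$ are mutually singular, so that
\[
\sum_aP[a]\big(H(P^a\,|\,R^\nu)-H(P^a_0\,|\,\Leb)\big)=H(P\,|\,R^\nu)+\mathcal E^0 .
\]
In both cases \eqref{eq:FP} follows from Jensen's inequality.

We now convolve $\rho_a^0$ and $\rho_a^0b_a$ in space with the heat kernel at a small time, and call the results $\rho_a$ and $\rho_a\tilde b_a$.
The equation is preserved, and so is the sum of the densities.
By convexity the energy in \eqref{eq:FP} decreases and $\mathcal E\geq\mathcal E^0$.
The new densities are bounded from below by a positive constant, and they satisfy \eqref{eq:ph2} with a strict inequality.

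The currents $j_a=\rho_a\tilde b_a-\frac\nu2\nabla\rho_a$ belong to $L^2(0,1;C^k)$ for every $k$, and their sum is divergence-free.
We extend them by zero, mollify them in time, and redefine
\[
\rho_a(t)=\rho_a(0)-\int_0^t\Div j_a .
\]
This preserves the sum and the masses of the densities, and changes them arbitrarily little in $C([0,1];C^1)$.
The fields $v_a=j_a/\rho_a$ then have the required properties.
\end{proof}

\subsection{The tilted dynamics}

In case (a) of Theorem~\ref{thm:main} we set $\theta'=\theta$.
In case (b) we set
\[
\theta'=\min\big(\theta,\ \kappa(\ell\log N)^{-1/2}\big).
\]
In both cases Theorem~\ref{thm:screen} applies to $\mu'=\mu_{\theta'}$, and we let $q_i$ be the functions of its point (ii).
As before $\mu=\mu_\theta$.
Replacing $\mu$ by $\mu'$ has a negligible cost:
\begin{equation}\label{eq:heat}
\frac{\nu_N}NH(\mu'\,|\,\mu)\to0,\qquad\max_i\int\Big|\frac{\nu_N}2\nabla_i\log\frac{\mu'}\mu\Big|^2\D\mu'\to0 .
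\end{equation}
To see this we may assume that $\theta'<\theta$.
The function $\theta\mapsto\log Z_\theta$ is convex with zero derivative at the origin, so $\int V\D\mu'\leq0$.
By Lemma~\ref{lem:static},
\[
H(\mu'\,|\,\mu)\leq\log Z_\theta\leq C\theta N\ell,
\]
and $\nu_N\theta\ell=2\kappa\ell\to0$.
Moreover $\theta'\int|\nabla_iV|^2\D\mu'=\int\Delta_iV\D\mu'\leq1$.
The second quantity in \eqref{eq:heat} is thus at most $\kappa^2/\theta'=\kappa(\ell\log N)^{1/2}$, which tends to zero.

Fix $s\in(0,\frac1{6n})$ and take $(\rho_a,v_a)$ from Lemma~\ref{lem:phases}.
We give each particle a color $c^i_t\in\mathcal I$, and we consider the probability densities
\[
\Psi_t(x,c)=\mu'(x)\prod_i\rho_{c^i}(t,x_i)\qquad\text{on }(\T^d)^N\times\mathcal I^N .
\]
Let $\QQ$ be the law of the following Markov process $(X_t,c_t)$, started from $\Psi_0$.
\begin{itemize}
\item The position $X^i$ solves the equation in \eqref{eq:sde} with the additional drift
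\[
b_i=\frac{\nu_N}2\nabla_i\log\frac{\mu'}\mu+\frac{\nu_N}2\nabla\log\rho_{c^i}(t,x_i)+q_i(x)\,v_{c^i}(t,x_i).
\]
\item The color $c^i$ jumps from $a$ to $a'$ at the rate
\[
\frac{\big[(1-q_i(x))\,(\partial_t\rho_{a'}-\partial_t\rho_a)(t,x_i)\big]_+}{|\mathcal I|\,\rho_a(t,x_i)} .
\]
\end{itemize}
For each $N$ the drift is smooth and the rates are Lipschitz continuous.

\begin{Lem}\label{lem:law}
Under $\QQ$, the law of $(X_t,c_t)$ is $\Psi_t$ for all $t$.
\end{Lem}

\begin{proof}
We check that $\Psi$ solves the forward equation.
The total drift of $X^i$ is $\frac{\nu_N}2\nabla_i\log\Psi_t+q_iv_{c^i}$.
Since $q_i\mu'$ does not depend on $x_i$, the motion contributes
\[
-\sum_i\Div_{x_i}(\Psi_tq_iv_{c^i})=\Psi_t\sum_iq_i\,\partial_t\log\rho_{c^i}(t,x_i).
\]
Since $\sum_a\partial_t\rho_a=0$, the jumps contribute
\[
\Psi_t\sum_i(1-q_i)\,\partial_t\log\rho_{c^i}(t,x_i).
\]
The sum of these two terms is $\partial_t\Psi_t$.
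\end{proof}

\begin{proof}[Proof of \eqref{eq:goal}]
Let $\tilde\PP$ be the law of the process with the same jump rates, no additional drift, and initial law $\mu(x)\prod_i\rho_{c^i}(0,x_i)$.
Under $\tilde\PP$ the positions have law $\PP$.
Given their whole trajectories, the initial colors are independent, with laws $a\mapsto\rho_a(0,X^i_0)$.
By Girsanov's theorem,
\[
H(\QQ\,|\,\tilde\PP)=H(\mu'\,|\,\mu)+\frac1{2\nu_N}\sum_i\E_\QQ\int_0^1|b_i|^2\D t .
\]
Each particle is uniformly distributed under $\mu'$.
Lemma~\ref{lem:law}, \eqref{eq:heat} and Theorem~\ref{thm:screen}(ii) therefore give
\begin{equation}\label{eq:cost}
\frac{\nu_N}NH(\QQ\,|\,\tilde\PP)\to\mathcal K .
\end{equation}

Let $E$ be the event on which the following three properties hold:
\begin{enumerate}[label=(\arabic*)]
\item the frequencies of the initial colors are within $s$ of $(P[a])_a$ in $\ell^1$;
\item $\sum_i\log\rho_{c_0^i}(0,X^i_0)\leq-N(\mathcal E-s)$;
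\item for all but at most $sN$ indices $i$, the itinerary of $X^i$ is $c^i_0$.
\end{enumerate}
Under $\Psi_0$ the positions equidistribute by Lemma~\ref{lem:static}, and the colors are conditionally independent.
Hence (1) and (2) hold with $\QQ$-probability tending to one.
The expected number of jumps of $c^i$ is at most a fixed multiple of $\int|1-q_i|\D\mu'$, which tends to zero.
Together with \eqref{eq:ph2} and Lemma~\ref{lem:law}, this shows that the expected proportion of exceptions in (3) is at most $s^2+o(1)$.
By Markov's inequality, $\QQ(E)\geq1-3s$ for large $N$.
The entropy inequality
\[
\log\tilde\PP(E)\geq-\frac{H(\QQ\,|\,\tilde\PP)+\log2}{\QQ(E)}
\]
and \eqref{eq:cost} then give
\begin{equation}\label{eq:low1}
\liminf_{N\to\infty}\frac{\nu_N}N\log\tilde\PP(E)\geq-\frac{\mathcal K}{1-3s}.
\end{equation}

It remains to forget the colors, which recovers the term $\nu\mathcal E$ lost in \eqref{eq:ph3}.
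On $E$ we have $D_n(L_N)\leq3s\leq1/n$.
Given the trajectories, the number of initial colorings satisfying (3) is at most
\[
\sum_{j\leq sN}\binom Nj|\mathcal I|^j\leq e^{N\varepsilon(s)},
\]
where $\varepsilon(s)\to0$ as $s\to0$.
Each of those which also satisfy (2) has conditional probability at most $e^{-N(\mathcal E-s)}$.
Therefore
\begin{equation}\label{eq:low2}
\tilde\PP(E)\leq e^{-N(\mathcal E-s-\varepsilon(s))}\,\PP\big(D_n(L_N)\leq1/n\big).
\end{equation}
By \eqref{eq:ph3}, \eqref{eq:low1} and \eqref{eq:low2}, the left-hand side of \eqref{eq:goal} is at least
\[
-\frac{I_\nu(P)+\nu\mathcal E+s}{1-3s}+\nu\big(\mathcal E-s-\varepsilon(s)\big).
\]
Since $0\leq\mathcal E\leq\log|\mathcal I|$, this tends to $-I_\nu(P)$ as $s\to0$.
\end{proof}

This proves Theorem~\ref{thm:main} when $\eta\geq N^{-20}$.

\section{Schr\"odinger's problem for the gas}\label{sec:cond}

\begin{proof}[Proof of Corollary~\ref{cor:cond}]
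The set of flows whose endpoint law is at distance less than $r$ from $\gamma$ is open and contains $\mathcal S$.
Hence
\[
\liminf_{N\to\infty}\frac{\nu_N}N\log\PP(E_{N,r})\geq-c .
\]
Let $F_r$ be the closed set of flows for which this distance is at most $r$.
Since $I_\nu$ has compact sublevel sets, $\inf_{F_r}I_\nu\to c$ as $r\to0$, which gives the first statement.
For the same reason $\inf_{F_r\setminus O}I_\nu\to\inf_{F_0\setminus O}I_\nu>c$.
For small $r$, the upper bound applied to $F_r\setminus O$ gives the second statement.
\end{proof}

\begin{Rem}
Let $(u,p)$ be a smooth solution of the incompressible Euler equations, with flow $\phi_t$, and let $\gamma=(\mathrm{Id},\phi_T)_\#\Leb$.
For small $T$, each path $t\mapsto\phi_{Tt}(y)$ is the unique minimizer of
\[
A(\omega)-T^2\int_0^1p(Tt,\omega_t)\D t
\]
among the paths with the same endpoints.
The pressure term has the same average under all incompressible flows.
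As observed in \cite{Bre89}, the law of these paths for uniform $y$ is therefore the only solution of $\REu(\gamma)$.
By Corollary~\ref{cor:cond} with $\nu=0$, the conditioned gas follows the Euler flow.
\end{Rem}

\appendix
\section{Point charges in dimension two}\label{app:point}

Here $d=2$ and $0\leq\eta<\bar\eta:=N^{-20}$.
Near the origin, $g$ is the sum of $-\frac1{2\pi}\log|y|$, of $\frac14|y|^2$ and of a harmonic function.
Let $\bar W$ be the kernel with cutoff $\bar\eta$.
Newton's theorem on radial charges gives the following three facts.
\begin{itemize}
\item We have $\nabla W=\nabla g$ outside $B(0,2\eta)$.
\item For $z\in[-\frac12,\frac12]^2\setminus\{0\}$ we have $-\nabla W(z)=a(z)z+O(1)$, with $0\leq a(z)\leq C|z|^{-2}$.
\item We have $W=\bar W+U+c$, where $|c|\leq C\bar\eta^2$, the function $U$ is supported in $\bar B(0,2\bar\eta)$, and $0\leq U(y)\leq\frac1{2\pi}\log\frac1{|y|}$ there.
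\end{itemize}

\subsection{Reduction to a positive radius}

Fix $N$, and let $\eta=0$.
The energy $V$ is bounded from below and tends to $+\infty$ at collisions.
Away from collisions $\Delta V\leq N$, so the generator applied to $V$ is bounded from above.
By It\^o's formula no collision occurs, and \eqref{eq:sde} has a unique global solution.

The solution with radius $\eta>0$, driven by the same noise from the same point, coincides with it until two particles come within distance $2\eta$.
As $\eta\to0$ the Gibbs measures converge in total variation, by dominated convergence.
Hence so do the laws of the processes.
We may thus replace $\eta_N=0$ by a radius in $(0,\bar\eta)$ for which the total variation distance is at most $e^{-N^2/\nu_N}$.
This does not affect the large deviation principle.

From now on $0<\eta<\bar\eta$.
Sections~\ref{sec:upper} and~\ref{sec:lower} use only the smoothness of $W$, the bound $\Delta W\leq1$, Lemma~\ref{lem:static} and Theorem~\ref{thm:screen}.
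Lemma~\ref{lem:static} remains true because $\int W=0$ and $W\geq\bar W-C\bar\eta^2$.
We are left with Theorem~\ref{thm:screen}.

\subsection{Proof of Theorem~\ref{thm:screen} for small charges}

Close pairs are controlled by the quantity
\[
M(x)=\sum_{i\neq j}\dist(x_i,x_j)^{-1}.
\]
We use the multiplier of the interaction Morawetz inequality \cite{CKSTT}.

\begin{Lem}\label{lem:mor}
For smooth $\Phi$ we have $\int\Phi^2M\D\mu\leq2\int|\nabla\Phi|^2\D\mu+CN^3\int\Phi^2\D\mu$.
\end{Lem}

\begin{proof}
Let $\zeta$ be even, smooth on $\T^2\setminus\{0\}$, and equal to $|y|$ near the origin.
Set $\nabla\zeta(0)=0$.
Then $\Delta\zeta\geq\dist(\cdot,0)^{-1}-C$.
Since $\zeta$ is semiconvex,
\[
z\cdot\big(\nabla\zeta(y+z)-\nabla\zeta(y)\big)\geq-C|z|^2 .
\]
Take $Y_i=-\sum_j\nabla\zeta(x_i-x_j)$, which is bounded by $CN$ and of class $W^{1,1}$ in $x_i$.
We have
\[
-\frac1\mu\Div(\mu Y)=\sum_{i\neq j}\Delta\zeta(x_i-x_j)+\frac\theta N\sum_{i<k}\nabla W(x_i-x_k)\cdot(Y_i-Y_k).
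\]
By semiconvexity and the form of $\nabla W$, each term of the last sum is at least $-CN$.
As $\theta\leq N$, we get $\mathcal D(Y)\geq2M-CN^3$, and we apply \eqref{eq:ibp}.
\end{proof}

Let $\varphi_i,r_i,\bphi_i,\Sigma$ be given by Lemma~\ref{lem:fund} for the kernel $\bar W$.
Passing from $\eta$ to $\bar\eta$ changes $\ell$ by at most a factor of two.
Put
\[
\sigma_i(y)=\frac\theta N\sum_{j\neq i}U(y-x_j)\geq0,\qquad\lambda_i=e^{r_i(x_i)+\sigma_i(x_i)}.
\]
Let $\Lambda$ be the event that all the particles are more than $4\bar\eta$ apart.
Let $\Lambda_i$ be the same event for the particles other than the $i$-th one.
We define $Y_i$ by \eqref{eq:Y} with this new weight $\lambda_i$, and multiply it by $\mathbf 1_{\Lambda_i}$.
This factor does not depend on $x_i$, and $\lambda_i\mu$ is still proportional to $e^{-\bphi_i}$.
Hence $\mathcal D(Y)=\sum_i\mathbf 1_{\Lambda_i}T_i$, with $T_i$ as in \eqref{eq:Ti}.

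On $\Lambda$ all the $\sigma_i(x_i)$ vanish, so \eqref{eq:key} holds.
Outside $\Lambda$ we have $1\leq4\bar\eta M$.
Consider then an index $i$ for which $\Lambda_i$ occurs, and let $d_i$ be the distance from $x_i$ to its nearest neighbor.
At most one term contributes to $\sigma_i(x_i)$.
\begin{itemize}
\item If $d_i\geq\bar\eta^5$, then $\sigma_i(x_i)\leq C\theta\log N/N\leq C\delta$.
So \eqref{eq:Ti2} applies, and \eqref{eq:fund1} gives $T_i\geq-C_KN$.
\item If $d_i<\bar\eta^5$, then $\lambda_i\leq2d_i^{-1/8}$.
Since $|\nabla\bphi_i|\leq C\theta/\bar\eta$ and $-\Delta\bphi_i\geq-C\theta$, we get
\[
T_i\geq-C_KN^2\bar\eta^{-2}d_i^{-1/4}\geq-C_KN^2\bar\eta M .
\]
\end{itemize}
Altogether, \eqref{eq:key} holds for all configurations once $\Sigma$ is replaced by $\mathbf 1_\Lambda\Sigma$ and $C_KN^3\bar\eta M=C_KN^{-17}M$ is subtracted from the right-hand side.

By Lemma~\ref{lem:mor}, this new term costs at most
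\[
C_KN^{-17}\int|\nabla\Phi|^2\D\mu+C_KN^{-14}\int\Phi^2\D\mu
\]
in \eqref{eq:ibp}.
Since $|\sum_i\Delta u_i/u_i|\leq C_KN$, it can be absorbed, and point (i) follows.

Taking $\Phi=1$ and $\xi_i=0$ gives, as before, $\int_\Lambda\Sigma\D\mu\leq N^{-4}$.
Lemma~\ref{lem:mor} also gives $\mu(\Lambda^c)\leq CN^{-17}$.
Hence $A_i=\Lambda_i\cap\{\|\varphi_i\|_\infty\leq C\delta\}$ has probability tending to one, uniformly in $i$.
We define $q_i$ by \eqref{eq:q}, where $\pi_i$ is now proportional to $e^{-\varphi_i-\sigma_i}$.
On $A_i$,
\[
\int\Big(\frac1{\pi_i}-1\Big)^2\pi_i=\int\frac1{\pi_i}-1\leq e^{C\delta}\int e^{\sigma_i}-1\leq e^{C\delta}\Big(1+N\int_{B(0,2\bar\eta)}|y|^{-1/8}\D y\Big)-1,
\]
which tends to zero.
After smoothing $\mathbf 1_{A_i}$ we obtain point (ii).
This completes the proofs of Theorems~\ref{thm:screen} and~\ref{thm:main}. \qed

\end{document}
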